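# Uniqueness of large mass G₂-monopoles on the Bryant–Salamon manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oliveira constructed a G₂-monopole of each mass on Λ²₋S⁴ and Λ²₋ℂP², and proved it unique among invariant monopoles on one homogeneous bundle. We prove that for large mass it is the only charge one monopole. No symmetry, nondegeneracy or rate of decay is assumed, and the bundle is arbitrary. We also prove a concentration estimate for monopoles of every charge.

## 1. Introduction

Let $M$ be $S^4$ or $\mathbb{CP}^2$, and give $X=\Lambda^2_-M$ the Bryant–Salamon structure $\varphi$, $\psi=*\varphi$ [BS]. The group $K=\mathrm{Spin}(5)$, respectively $SU(3)$, acts with cohomogeneity one. Let $\rho$ be the distance to the zero section. A *monopole* is a smooth solution of
$$F_A\wedge\psi=*\nabla_A\Phi$$
on an $SU(2)$- or $SO(3)$-bundle. We identify the Lie algebra with $(\mathbb R^3,\times)$. At infinity we assume only that
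$$|F_A|\to0,\qquad |\Phi|\to m\in(0,\infty).\tag{1.1}$$
The number $m$ is the *mass*. The *charge* $k$ is the degree of $-\Phi/|\Phi|$ on a large sphere in a fibre of $X\to M$. We shall see that $\|\nabla_A\Phi\|_{L^2}^2=16\pi km\operatorname{Vol}(M)$, so $k\ge1$ unless $\Phi$ is parallel.

### Previous results

Donaldson and Segal [DS] proposed that counting monopoles of large mass should amount to counting compact coassociative submanifolds. In $X$ the only such submanifold is the zero section.

* Oliveira [O] proved that on a particular homogeneous bundle there is exactly one **$K$-invariant** monopole of each mass with $\nabla_A\Phi\neq 0$. It has charge one, and its Higgs field vanishes exactly on the zero section. As $m\to\infty$, a BPS monopole bubbles off along the fibres and a Dirac monopole remains.
* Fadel, Nagy and Oliveira [FNO] determined the asymptotics of general monopoles and set up their Fredholm theory.
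* Parise–Pigati–Stern [PPS], Li [L1] and Fadel–Oliveira [FO] showed that large mass sequences concentrate on calibrated cycles.
* When this cycle is smooth, Li [L2] obtains, under additional hypotheses, a Fueter section or a multivalued harmonic form as a rescaled subsequential limit.

These results do not determine the moduli space at any finite mass without a symmetry assumption. For G₂-instantons on Bryant–Salamon manifolds, the symmetry assumption has been removed under an unobstructedness hypothesis [D, ST].

### New results

**Theorem A.** *There is $m_0$ with the following property. Let $(A,\Phi)$ be a monopole on any $SU(2)$- or $SO(3)$-bundle over $X$, satisfying (1.1), with charge one and mass $m\ge m_0$. Then the associated $SO(3)$-monopole is isomorphic to Oliveira's monopole of mass $m$.*

Since $X$ is simply connected, a lift to $SU(2)$ is unique when it exists. Thus for $m\ge m_0$ the full charge one moduli space is a single point, as the Donaldson–Segal picture predicts. Such monopoles are automatically $K$-invariant, and the large mass limits in [O] hold for every sequence of charge one monopoles with $m\to\infty$.

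For the second result, split $TX$ into vertical and horizontal parts. Let $F^{\rm mix}$ be the mixed part of $F_A$, and $F^+$ its horizontal self-dual part. Let $\nabla^h\Phi$ be the horizontal derivative, and let $\perp$ denote the component orthogonal to $\Phi$.

**Theorem B.** *There is a constant $C$ such that every monopole satisfying (1.1), with charge $k\ge1$ and mass $m\ge4k$, obeys*
$$\int_X\Big(|F^{\rm mix}|^2+|F^+|^2+|\nabla^h\Phi|^2+\min(\rho,1)^2\,|(\nabla_A\Phi)^\perp|^2\Big)\le \frac{Ck^3}{m}.$$

The constant $m_0$ comes from a compactness argument and is not explicit. We do not prove uniqueness for $m<m_0$.

### Method

We find a weighted Chern–Weil identity of the form
$$\int_X(\text{nonnegative horizontal terms})+\int_M\big(J(\text{restriction to a fibre})-J(\text{invariant solution})\big)=0.$$
The weights are chosen so that the invariant solution is a critical point of the three-dimensional functional $J$. We then show that for large mass it is the unique global minimiser. All compactness arguments take place in dimension three.

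The identity is a relative of the Bogomolny trick and of Li's reverse Poincaré inequality [L2]. The minimisation follows the compactness-and-linearisation scheme of Bianchi–Egnell [BE]. Section 6 adapts arguments from [FNO] and [L1].

Besides Oliveira's solutions and standard elliptic theory, including Uhlenbeck's theorems [U], we use two classical facts about the Bogomolny equation $*F=\nabla\Phi$ on $\mathbb R^3$ [JT, H, T, AH].

**(M1)** For a finite energy solution, $|\Phi|$ has a limit at infinity. If the limit is $1$ and $\int|\nabla\Phi|^2=4\pi$, the solution is gauge equivalent to a translate of the BPS monopole.

**(M2)** At the BPS monopole, the $L^2$ solutions of the linearised equation in Coulomb gauge are spanned by four mutually orthogonal fields: $(\nabla\Phi,0)$ and the translations $(\iota_{\partial_i}F,\nabla_i\Phi)$.

## 2. The equations and the invariant solutions

Normalise $g_M$ to have scalar curvature $12$, and let $\nu$ be its volume form. Use local frames
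$$\Omega_1=e^{12}-e^{34},\qquad\Omega_2=e^{13}-e^{42},\qquad\Omega_3=e^{14}-e^{23},$$
with fibre coordinates $y\in\mathbb R^3$. Let $D$ be the Levi-Civita derivative and $\theta=Dy$. Then
$$D\Omega=0,\qquad D\theta=\Omega\times y,\qquad \Omega_i\wedge\Omega_j=-2\delta_{ij}\nu .$$
Put $s=|y|$, $\hat y=y/s$, $c=\sqrt{1+s^2}$ and $d\mu=\theta_{123}\wedge\nu$. Put $\sigma_1=\theta_2\wedge\theta_3$, and cyclically. A subscript $r$ denotes the radial component; for example $\Omega_r=\hat y\cdot\Omega$. The Bryant–Salamon structure is
$$g=c^{-1}\textstyle\sum\theta_i^2+2c\,g_M,\qquad \varphi=c^{-3/2}\theta_{123}+2c^{1/2}\,\theta\cdot\Omega,\qquad \psi=4c^2\nu-2\,\sigma\cdot\Omega .$$
Its volume form is $4c^{1/2}d\mu$, and $d\rho=c^{-1/2}ds$. The structure equations give
$$\begin{gathered}d(\sigma\cdot\Omega)=4s\,ds\wedge\nu,\qquad d(\sigma_r\wedge\Omega_r)=2s^{-1}\theta_{123}\wedge\Omega_r,\\ d\Omega_r=d(s^{-2}\sigma_r)=s^{-1}(\theta\cdot\Omega-ds\wedge\Omega_r).\end{gathered}\tag{2.1}$$

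Decompose
$$F=\sum B_i\sigma_i+\sum\theta_i\wedge G_i-\sum\Lambda_i\Omega_i+F^+,\qquad \nabla\Phi=\sum E_i\theta_i+H,$$
where $G_i$ and $H$ are horizontal 1-forms. In Sections 2–5, norms are taken with $g_M$ and the Euclidean fibre metric. Define $I_i$ on 1-forms by $\vartheta\wedge\Omega_i=*_MI_i\vartheta$. These are orthogonal complex structures with $I_1I_2=-I_3$. The monopole equation becomes
$$\Lambda=c^2B-c^{3/2}E,\qquad \sum I_iG_i=c^{-1/2}H.\tag{2.2}$$

Oliveira's monopole lives on the pullback of $\Lambda^2_-M$ and has the form
$$A=D-(1-a(s))\,\hat y\times D\hat y,\qquad \Phi=-h(s)\,\hat y.\tag{2.3}$$
It has $G=H=F^+=0$. Put $\beta=(1-a^2)/s^2$. In a frame whose first vector is $\hat y$,
$$-B=\operatorname{diag}\Big(\beta,-\frac{a'}s,-\frac{a'}s\Big),\quad -E=\operatorname{diag}\Big(h',\frac{ah}s,\frac{ah}s\Big),\quad -\Lambda=\operatorname{diag}(1,a,a).\tag{2.4}$$
With $b=ca$, equation (2.2) reads
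$$b'=-c^{-1/2}hb,\qquad h'=c^{-3/2}s^{-2}(1-b^2).\tag{2.5}$$
By [O, Theorem 1 and Appendix A], for each $m>0$ there is a smooth monopole (2.3) with $b(0)=1$, with $0<b<1$ for $s>0$, and with $h$ increasing from $0$ to $m$.

We rescale a fibre by $x=my$, $r=|x|$, and divide the Higgs field by $m$. Write $u_m$ for the rescaled restriction of (2.3). Its profiles are $a_m(r)=a(r/m)$, $b_m(r)=b(r/m)$ and $h_m(r)=h(r/m)/m$. The BPS monopole $u_\infty$ has $a_\infty=r/\sinh r$ and $h_\infty=\coth r-1/r$.

In Sections 2–5 we take $m\ge4$, and constants are independent of $m$. The symbol $\Gamma$ denotes a weight $Ce^{-\sqrt r/C}$, whose constant may increase from line to line.

**Lemma 1.** *We have*
$$1-h_m\le 1/r,\qquad h_m'/h_m\le2/r,\qquad a_m+|a_m'|\le\Gamma,\qquad h_m'(0)>0.$$
*The functions $h_m/r$ and $(1-b_m)/r^2$ are uniformly bounded. As $m\to\infty$ they converge to their BPS counterparts, locally uniformly on $[0,\infty)$. Hence $u_m$ and its fields $B,E$ converge locally uniformly to those of $u_\infty$.*

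*Proof.* The rescaled profiles satisfy (2.5) in the variable $r$, with $c^2=1+r^2/m^2$. The second equation gives $1-h_m\le1/r$. Since $c\le1+r$, the first then gives the decay of $a_m$ and $a_m'$. It also gives $1-b_m\le rh_m$, whence $h_m'/h_m\le 2/r$.

Put $S=h_m/r$ and $T=(1-b_m)/r^2$. Then
$$rS'=c^{-3/2}T(2-r^2T)-S,\qquad rT'=c^{-1/2}S(1-r^2T)-2T.$$
Add these and use $r^2T\le r$. This gives $|(\log(S+T))'|\le C$ on $(0,1]$. As $S+T\le2$ at $r=1$, both functions are bounded. It follows that $(r^3(S-2T))'=O(r^4)$, so $S-2T=O(r^2)$. Thus $S(0)>0$, and $S,T$ are uniformly Lipschitz. Any subsequential limit is a regular solution of the Euclidean equations with mass one, so it is the BPS solution. ∎

## 3. A pointwise identity

Fix the profile $h$ of mass $m$ and define
$$W=\tfrac45(c^{5/2}-1),\qquad \zeta=\frac1{s^2h}\int_0^s t^2h(t)\,(c^{1/2})'(t)\,dt .$$
Then $W'=2sc^{1/2}$, and $\zeta/s^2$ is a smooth function of $y$. We have $s^2(c^{1/2})'=\frac14(s^2/c^2)W'$. Since $h$ and $s^2/c^2$ increase,
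$$0\le\zeta\le \frac{W}{4c^2}\le\frac{c^{1/2}}5.\tag{3.1}$$
Introduce the smooth invariant forms
$$\tau_1=\Big(\int_0^s\frac{t^2}{c}\,dt\Big)\frac{\sigma_r}{s^2}+\Big(\int_0^sc\,dt\Big)\Omega_r,\qquad \psi_1=W\nu-\tfrac12c^{1/2}\sigma\cdot\Omega+\tfrac12\zeta\,\sigma_r\wedge\Omega_r .$$
By (2.1) and the definition of $\zeta$,
$$d\tau_1=c^{-1}\theta_{123}+c\,\theta\cdot\Omega,\qquad d\psi_1=-\frac{\zeta h'}{2h}\,\theta_{123}\wedge\Omega_r .$$

**Proposition 2.** *Every monopole on $X$ satisfies*
$$d\Big(\tfrac14\langle F\wedge F\rangle\wedge\tau_1+\langle\Phi,F\rangle\wedge\psi_1\Big)=(\mathcal D+q^0)\,d\mu,$$
*where*
$$q^0=\frac{|\Lambda|^2}{2c}+W\langle E,B\rangle+\zeta\Big\langle E_r-\frac{h'}h\Phi,\Lambda_r\Big\rangle,$$
$$\mathcal D=\tfrac14\big(c|G|^2+|H|^2+c^{-1}|F^+|^2\big)-\tfrac12\zeta\langle H,I_rG_r\rangle\ \ge\ \tfrac15\big(c|G|^2+|H|^2+c^{-1}|F^+|^2\big).$$

*Proof.* Squaring the second equation of (2.2) gives
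$$c^{-1}|H|^2=|G|^2+2\sum_{\rm cyclic}\langle G_j,I_iG_k\rangle.$$
Using this, and writing 7-forms as multiples of $d\mu$, we find
$$\begin{aligned}
\langle F\wedge F\rangle\wedge\theta_{123}&=|F^+|^2-2|\Lambda|^2,\\
\langle F\wedge F\rangle\wedge\theta\cdot\Omega&=4\langle B,\Lambda\rangle+|G|^2-c^{-1}|H|^2,\\
\langle\nabla\Phi\wedge F\rangle\wedge\nu&=\langle E,B\rangle,\\
\langle\nabla\Phi\wedge F\rangle\wedge\sigma_i\wedge\Omega_i&=2\langle E_i,\Lambda_i\rangle-\langle H,I_iG_i\rangle\quad\text{(no sum)},\\
\langle\Phi,F\rangle\wedge\theta_{123}\wedge\Omega_r&=2\langle\Phi,\Lambda_r\rangle .
\end{aligned}$$
Expand the exterior derivative using the Bianchi identity, and substitute these formulas. The identity follows from $cB-c^{1/2}E=\Lambda/c$ and $\sum\langle H,I_iG_i\rangle=c^{-1/2}|H|^2$. The lower bound follows from (3.1). ∎

## 4. The fibre functional

For an arbitrary pair $(A,\Phi)$ on $\mathbb R^3$, put $B=*F$ and $E=\nabla\Phi$, and *define* $\Lambda$ by (2.2). Then $q^0$ is a quadratic form in $z=(\Phi,B,E)$.

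**Lemma 3.** *The restriction of (2.3) to a fibre is a critical point of $\int q^0$ under compactly supported variations.*

*Proof.* The functional is invariant under simultaneous rotations of space and of the Lie algebra. It is also invariant under $(A,\Phi)\mapsto(\iota^*A,-\iota^*\Phi)$, where $\iota(y)=-y$. The pairs fixed by these symmetries are exactly those of the form (2.3). By averaging a variation over this compact group, it suffices to vary the two profiles, keeping the coefficients of $q^0$ fixed.

At (2.4), the derivative of $q^0$ in the Higgs profile is $p_0=-\zeta h'/h$. Its derivatives in the radial entries of $-B$ and $-E$ are
$$p_1=c+Wh',\qquad p_2=\zeta-c^{1/2}+W\beta.$$
Its derivatives in one tangential entry of each are
$$p_3=a(c+Wh/s),\qquad p_4=-c^{1/2}a-Wa'/s.$$
The two Euler–Lagrange expressions are
$$(sp_3)'-ap_1+shp_4=sb'+W'ah-sc^{1/2}ah,$$
$$(s^2p_2)'-2sap_4-s^2p_0=h^{-1}(s^2h\zeta)'-s^2(c^{1/2})'.$$
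The first vanishes by (2.5), and the second by the definition of $\zeta$. ∎

Let $Q(B,E)$ be $q^0$ with the term containing $\Phi$ omitted. Put $e=c^{-1/2}E$, $\ell=B-e$ and $\omega=Wc^{-5/2}$. Then $\frac45s^2c^{-2}\le\omega\le\frac45$. By (3.1),
$$c^{-3}Q\ge\tfrac12|\ell|^2+\omega|e|^2-\tfrac54\omega|e||\ell|\ge\tfrac1{10}|\ell|^2+\tfrac15\omega|e|^2.\tag{4.1}$$

The integral of $q^0$ diverges because of the abelian tail of a monopole. We remove the tail by subtracting a divergence. Put
$$N=\Phi/h,\qquad \tilde B=B-\beta\,\hat y\otimes N,\qquad \tilde E=E-h'\,\hat y\otimes N=h\nabla N.$$
Since $c^2\beta-c^{3/2}h'=1$,
$$q^0=Q(\tilde B,\tilde E)+p_1\langle N,\tilde B_r\rangle+p_2\langle N,\tilde E_r\rangle+\Big(\frac1{2c}+Wh'\beta\Big)|N|^2 .$$
Define two functions and a vector field by
$$Y=\int_0^sp_1\,dt,\qquad Z=\tfrac12s^2(hp_2+Y\beta),\qquad U=Y\langle N,\tilde B\rangle+Zs^{-2}|N|^2\hat y .$$
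The Bianchi identity gives $\operatorname{div}_A\tilde B=2aa's^{-2}N-\beta\tilde E_r/h$. Differentiating $Z$ gives
$$Z'=s^2\Big(\frac1{2c}+Wh'\beta\Big)-sc^{1/2}ha^2-aa'(Wh+Y).$$
Therefore
$$q^0-\operatorname{div}U=Q(\tilde B,\tilde E)-\frac Yh\langle\tilde E,\tilde B\rangle+\frac{sc^{1/2}ha^2+aa'(Wh-Y)}{s^2}|N|^2.\tag{4.2}$$
Also $W\le s^2c^{1/2}$ and $h'\le c^{-3/2}s^{-2}$, so $0\le Y\le2sc$.

Fix a large $r_0\geq 2$. Take a cutoff $0\le\chi(r)\le1$ equal to $0$ for $r\le r_0$ and to $1$ for $r\ge2r_0$. Set
$$q=q^0-\operatorname{div}(\chi U)+m^{-2}\operatorname{div}\big((1-\chi)\langle\Phi,B\rangle\big).\tag{4.3}$$
This is again a quadratic form in $(\Phi,B,E)$. Pass to rescaled variables by
$$q_m(\Phi,B,E)=m^{-2}q(m\Phi,m^2B,m^2E),\qquad J_m(v)=\int_{\mathbb R^3}q_m(z(v))\,dx .$$
Thus $\int q\,dy=m^{-1}J_m$. Until the end of Section 5 all fields are rescaled. We now include the cutoff in the tildes:
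$$\tilde B=B-\chi\frac{1-a_m^2}{r^2h_m}\hat x\otimes\Phi,\qquad \tilde E=E-\chi\frac{h_m'}{h_m}\hat x\otimes\Phi.$$
Put
$$|z|_m^2=m^2|\tilde B-c^{-1/2}\tilde E|^2+(1+r^2)(|\tilde B|^2+|\tilde E|^2).$$
Let $P_m$ be the differential of the quadratic form $q_m$ at $z(u_m)$.

**Lemma 4.** *For a suitable fixed $r_0$, the following hold.*

1. *$q_m(z)\ge C^{-1}|z|_m^2-\Gamma|\Phi|^2$.*
2. *The coefficients of $q_m-\frac12m^2c^3|\ell|^2$ converge in $L^\infty_{\rm loc}$ to those of a form $q_\infty$.*
3. *$|P_m|\le\Gamma$, and $P_m$ converges in $L^\infty_{\rm loc}$ to some $P_\infty$. On the subspace $B=E$, this is the differential of $q_\infty$ at $z(u_\infty)$. The numbers $J_m(u_m)$ are bounded and converge to $J_\infty(u_\infty)$, where $J_\infty=\int q_\infty$.*
4. *Suppose $m\to\infty$ and that triples $w_m$ converge weakly to $w$ in $L^2_{\rm loc}$. Suppose their first components converge in $L^2(\Gamma dx)$, and $\int q_m(w_m)\le C$. Then $w$ satisfies $B=E$, and $\int q_\infty(w)\le\liminf\int q_m(w_m)$.*

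*Proof.* By (4.2),
$$q_m=m^2Q(\tilde B,\tilde E)+\Big(1-\chi-\chi\frac{mY}{h_m}\Big)\langle\tilde E,\tilde B\rangle+\mathcal R_m,\qquad |\mathcal R_m|\le C\mathbf 1_{r\le2r_0}|\Phi||z|+\Gamma|\Phi|^2 .\tag{4.4}$$
The bound uses Lemma 1 and the estimates $m^2W\le r^2c^{1/2}$, $m^2\zeta\le r^2$ and $mY\le2rc$. The large coefficient $m^2$ causes no loss, because $\ell-\tilde\ell=m^{-2}c^{-2}\chi\,\hat x\otimes\Phi/h_m$.

By (4.1), the first term of (4.4) is at least
$$\frac c{10}\Big(m^2|\tilde\ell|^2+r^2(|\tilde\ell|^2+|\tilde e|^2)\Big).$$
The term containing $Y$ has absolute value at most $4\chi rc^{3/2}|\tilde e|(|\tilde e|+|\tilde\ell|)$. Since $c\le1+r$, it is absorbed when $r_0$ is large. Also
$$(1-\chi)\langle\tilde E,\tilde B\rangle\ge\tfrac12(1-\chi)c^{1/2}(|\tilde e|^2-|\tilde\ell|^2).$$
Its negative part is absorbed because $m\ge4$, and its positive part controls $\tilde e$ near the origin. Young's inequality applied to $\mathcal R_m$ now proves (1).

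Statement (2) follows from Lemma 1. At $u_m$ we have $|\tilde B|+|\tilde E|+m^2|\tilde\ell|\le\Gamma$, and $m^2\ell=-c^{-2}\operatorname{diag}(1,a_m,a_m)$ converges. Together with $q_m(z(u_m))=\frac12P_m(z(u_m))$, this gives (3).

In (4), the equality $B=E$ follows from (1). Write $w=(\Phi,E,E)$ and put $w_m'=(\Phi,c^{-1/2}E,E)$. The form $\hat q_m=q_m+\Gamma|\Phi|^2$ is nonnegative, so
$$\hat q_m(w_m)\ge2\hat q_m(w_m,w_m')-\hat q_m(w_m').$$
Since $\ell(w_m')=0$, the term $\frac12m^2c^3|\ell|^2$ contributes nothing on the right. Integrate over a ball, pass to the limit using (2), and let the ball exhaust $\mathbb R^3$. ∎

## 5. The invariant solution is the unique minimiser

Write $\mathbb B_R$ for the ball of radius $R$. Call a smooth pair on $\mathbb R^3$ *admissible* if $|\Phi|\le1$, $|\Phi|\to1$ at infinity, and $\int_{\partial\mathbb B_R}\langle\Phi,F\rangle\to4\pi$.

**Theorem 5.** *There is $m_0$ such that, for $m\ge m_0$, every admissible pair $v$ with $J_m(v)\le J_m(u_m)$ is gauge equivalent to $u_m$.*

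We first prove two lemmas about $u_\infty=(A,\Phi)$. For $\xi=(\alpha,\eta)$, write $z(u_\infty+\xi)=z(u_\infty)+\mathcal L\xi+\mathcal N(\xi)$, where
$$\mathcal L\xi=(\eta,\ *d_A\alpha,\ \nabla\eta+[\alpha,\Phi]),\qquad \mathcal N(\xi)=(0,\ \tfrac12*[\alpha\wedge\alpha],\ [\alpha,\eta]).$$
Define $\mathcal L_m$ in the same way at $u_m$. Divergences do not affect criticality, so Lemma 3 gives
$$\int P_m(\mathcal L_m\xi)=0\tag{5.1}$$
for compactly supported $\xi$. Passing to the limit gives the same for $m=\infty$. By a cutoff, (5.1) also holds when its integrand is integrable and $\|\xi\|_{L^2(\mathbb B_R)}$ grows polynomially. Put
$$\mathcal H(\xi)=\int\big(q_\infty(\mathcal L\xi)+P_\infty(\mathcal N(\xi))\big).$$

**Lemma 6.** *Let $u^p$ be the BPS monopole centred at $p$, and let $\xi_p=(\iota_pF,\nabla_p\Phi)$. Then*
$$J_\infty(u^p)=J_\infty(u_\infty)+4\pi|p|^2,\qquad \mathcal H(\xi_p)=4\pi|p|^2 .$$

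*Proof.* For a solution of $B=E$ and $R>2r_0$, (4.3) gives
$$\int_{\mathbb B_R}q_\infty=\int_{\mathbb B_R}r^2|E|^2-\frac{Y_\infty}{h_\infty}\int_{\mathbb B_R}|E|^2-\frac{Z_\infty-Y_\infty(1-a_\infty^2)}{R^2}\int_{\partial\mathbb B_R}\frac{|\Phi|^2}{h_\infty^2}.$$
Here $Y_\infty=\lim mY$ and $Z_\infty=\lim mZ$ are evaluated at $R$. Both are $O(R)$, since $Y_\infty'=2-a_\infty^2$ and $2Z_\infty=Y_\infty(1-a_\infty^2)-R^2h_\infty a_\infty^2$.

Translation changes $\int_{\mathbb B_R}|E|^2$, and the values of $|\Phi|^2$ on $\partial\mathbb B_R$, by $O(R^{-2})$. So it changes the last two terms by $O(1/R)$.

The BPS density $|E|^2$ is radial and has integral $4\pi$. It equals $r^{-4}$ up to exponentially small terms. For $u^p$, the first term is the integral of $(r^2+2p\cdot x+|p|^2)|E|^2$ over $\mathbb B_R-p$. The boundary of this ball is $r=R-p\cdot\hat x+O(1/R)$, and $p\cdot\hat x$ has mean zero. Hence the first term changes by $4\pi|p|^2+o(1)$. This proves the first formula.

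Parallel transport along the segments $[x,x+tp]$ puts $u^{-tp}$ in the form $u_\infty+\xi^t$. Here $\xi^t/t$ is bounded and tends to $\xi_p$ in $C^1_{\rm loc}$. The first component of $w^t=z(u_\infty+\xi^t)-z(u_\infty)$ is $O(t(1+r)^{-2})$. Its other two components are equal and are $O(t(1+r)^{-3})$. By (5.1),
$$4\pi t^2|p|^2=\int\big(q_\infty(w^t)+P_\infty(\mathcal N(\xi^t))\big).$$
The integrand is $O(t^2(1+r)^{-4})$. Divide by $t^2$ and use dominated convergence. ∎

Put $n=-\hat x$ and $\mathcal G\gamma=(\nabla\gamma,[\Phi,\gamma])$, still at $u_\infty$. Say that $\xi$ is *Coulomb on $\mathbb B_L$* if it is $L^2(\mathbb B_L)$-orthogonal to $\mathcal G\gamma$ for all $\gamma\in H^1(\mathbb B_L)$. Let $|z|_*^2=(1+r^2)(|\tilde B|^2+|\tilde E|^2)$, with the tildes defined by the BPS profiles.

**Lemma 7.** *If $L\ge4r_0$ and $\xi=(\alpha,\eta)\in H^1(\mathbb B_L)$ is Coulomb, then*
$$\|\xi\|_{H^1(\mathbb B_L)}^2\le C\int_{\mathbb B_L}\big(|\mathcal L\xi|_*^2+\langle n,\eta\rangle^2+\Gamma|\xi|^2\big),$$
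*with $C$ and $\Gamma$ independent of $L$.*

*Proof.* Denote the integral by $\mathcal I$, and let $\tilde B,\tilde E$ refer to the triple $\mathcal L\xi$. For $r\ge2r_0$ we have $|\nabla n|\le\Gamma$, and
$$h_\infty^{-1}\tilde E=\nabla(\eta/h_\infty)+\alpha\times n,\qquad \langle n,\tilde B\rangle=*d\langle n,\alpha\rangle+O\big(r^{-2}|\langle n,\eta\rangle|+\Gamma|\xi|\big).$$
Take a cutoff $\chi_1$ equal to $0$ for $r\le2r_0$ and to $1$ for $r\ge3r_0$. Then $\vartheta=\chi_1\langle n,\alpha\rangle$ satisfies $\|r\,d\vartheta\|_2^2\le C\mathcal I$.

Write $\vartheta=df+\vartheta_0$, where $\vartheta_0$ is orthogonal to all gradients and $f$ has mean zero on $\mathbb B_1$. We claim that
$$\|\vartheta_0\|_2\le C\|r\,d\vartheta\|_2.$$
This inequality is scale invariant, so it suffices to prove it on the unit ball. There Hodge theory gives $\vartheta_0=\operatorname{curl}w$, with $w$ normal to the boundary and $\|w\|_{H^1}\le C\|\vartheta_0\|_2$. Hence $\|\vartheta_0\|_2^2\le\|r\,d\vartheta\|_2\|w/r\|_2$, and Hardy's inequality proves the claim.

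Poincaré's inequality gives $\|f\|_{L^2(\mathbb B_t)}\le Ct^3\|df\|_{L^2(\mathbb B_t)}$ for $1\le t\le L$. Since $df=\vartheta-\vartheta_0$, it follows that $\|\Gamma f\|_2^2\le C\mathcal I$, after enlarging the weight in $\mathcal I$.

Now take $\gamma=\chi_1(fn-n\times\eta/h_\infty)$. Then
$$\xi-\mathcal G\gamma=\chi_1\big(\vartheta_0\,n+h_\infty^{-1}n\times\tilde E,\ \langle n,\eta\rangle n\big)+O\big(\Gamma(|f|+|\xi|)\big).$$
By the Coulomb condition, $\|\xi\|_2^2\le\|\xi-\mathcal G\gamma\|_2^2\le C\mathcal I$.

The Coulomb condition also says that $d_A^*\alpha=[\Phi,\eta]$ and that $\alpha$ is tangent to the boundary. On a ball, such a form satisfies Gaffney's inequality $\|\partial\alpha\|_2^2\le\|d\alpha\|_2^2+\|d^*\alpha\|_2^2$. Since $u_\infty$ is bounded, the derivatives of $\xi$ are therefore bounded in $L^2$ by $C(\|\mathcal L\xi\|_2+\|\xi\|_2)$. ∎

### Proof of Theorem 5

Suppose there are counterexamples $v_m$ along a sequence $m\to\infty$. We pass to subsequences freely.

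**Step 1: convergence to the centred BPS monopole.** Lemma 4 gives $\int|z(v_m)|_m^2\le C$. Hence
$$\int_{r>R}(|B|^2+|E|^2)\le \frac C{1+R}\quad (R\geq 0),\qquad \int\langle E,B\rangle=4\pi,\qquad \int\frac{(1-|\Phi|)^2}{r^2}\le C.$$
The second statement uses admissibility, and the third uses Hardy's inequality.

By Uhlenbeck's weak compactness theorem, which applies because $2>3/2$, the $v_m$ converge weakly in $H^1_{\rm loc}$ after gauge transformations. By Lemma 4(4), the limit $v$ satisfies $B=E$ and $J_\infty(v)\le J_\infty(u_\infty)$.

For a compactly supported function $f$, the quantity $\int f\langle E,B\rangle=-\int\nabla f\cdot\langle\Phi,B\rangle$ passes to the limit. The tail bound then shows that $v$ has $\int|E|^2=4\pi$. The Hardy bound shows that it has mass one. By (M1), $v=u^p$ up to gauge. Lemma 6 forces $p=0$. So we may assume $v_m\to u_\infty$ in $L^4_{\rm loc}$.

**Step 2: gauge fixing.** Fix $L$. The BPS connection is irreducible on $\mathbb B_L$, so the Neumann operator $\mathcal G^*\mathcal G:W^{1,4}\to(W^{1,4/3})^*$ is invertible there. By the implicit function theorem, for large $m$ there is a gauge in which $\xi_m=v_m-u_m$ is Coulomb on $\mathbb B_L$ and tends to $0$ in $L^4(\mathbb B_L)$. Since the original pairs are smooth, elliptic regularity makes $\xi_m$ smooth up to the boundary.

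By a diagonal argument, we may take $L=L_m\to\infty$ so slowly that
$$L\Big(\|\xi_m\|_{L^4(\mathbb B_L)}+\sup_{\mathbb B_L}\big(|u_m-u_\infty|+|z(u_m)-z(u_\infty)|\big)\Big)\to0.\tag{5.2}$$
Extend the gauge outside $\mathbb B_L$ by radial parallel transport. Write $\xi_m=(\alpha_m,\eta_m)$ and set
$$w_m=z(v_m)-z(u_m)=\mathcal L_m\xi_m+\mathcal N(\xi_m),\qquad t_m^2=\|\xi_m\|_{H^1(\mathbb B_L)}^2+\int_{\mathbb R^3}|w_m|_m^2<\infty.$$

For $r\ge L$, neither connection has a radial component. Thus
$$|\partial_r(r\alpha_m)|\le r|\tilde B(w_m)|,\qquad \partial_r(\eta_m/h_m)=\tilde E_r(w_m)/h_m.$$
Integrating along rays and using the trace inequality gives
$$\|\xi_m\|_{L^2(\partial\mathbb B_r)}\le Cr\,t_m\qquad(r\ge L).\tag{5.3}$$
In particular $t_m>0$, since $v_m$ is not equivalent to $u_m$.

**Step 3: the difference does not escape to infinity.** By (5.1) and (5.3),
$$0\ge J_m(v_m)-J_m(u_m)=\int q_m(w_m)+\int P_m(\mathcal N(\xi_m)).\tag{5.4}$$
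Lemma 4 therefore gives
$$\int|w_m|_m^2\le C\int\Gamma|\xi_m|^2.\tag{5.5}$$

We now bound the right side of Lemma 7. By (5.2) and the Sobolev inequality,
$$\int_{\mathbb B_L}|\mathcal L\xi_m|_*^2\le C\int|w_m|_m^2+o(t_m^2).$$

For $r\ge2r_0$, let $N=n+\eta_m/h_m$, the Higgs field of $v_m$ divided by $h_m$. Then $|N|\le2$ and $|N|\to1$ at infinity. Since $\tilde E_r(u_m)=0$, we also have $|\partial_r|N||\le2|\tilde E_r(w_m)|$. Hardy's inequality along rays gives
$$\int_{r\ge2r_0}(|N|-1)^2\le\tfrac49\int_{r\ge2r_0}r^2\big|\partial_r|N|\big|^2\le C\int|w_m|_m^2 .$$
Now $2\langle n,\eta_m\rangle/h_m=|N|^2-1-|\eta_m|^2/h_m^2$, and $\|\eta_m\|_{L^4(\mathbb B_L)}^2=o(t_m)$. Hence
$$\int_{\mathbb B_L\setminus\mathbb B_{2r_0}}\langle n,\eta_m\rangle^2\le C\int|w_m|_m^2+o(t_m^2).$$
Combining these estimates with Lemma 7 and (5.5), we obtain for large $m$
$$t_m^2\le C\int\Gamma|\xi_m|^2.\tag{5.6}$$

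**Step 4: linearisation.** The fields $\xi_m/t_m$ converge weakly in $H^1_{\rm loc}$ to some $\xi\in H^1(\mathbb R^3)$. By Rellich's theorem and (5.3), they converge strongly in $L^2(\Gamma dx)$. By (5.6), $\xi\ne0$.

Moreover $w_m/t_m\to\mathcal L\xi$ weakly in $L^2_{\rm loc}$. Divide (5.4) by $t_m^2$ and apply Lemma 4(3) and (4). We find that $\xi$ solves the linearised Bogomolny equation and that $\mathcal H(\xi)\le0$.

The Coulomb conditions pass to the limit. They give $\mathcal G^*\xi=0$, and they show that $\xi$ is orthogonal to $\mathcal G\Phi=(\nabla\Phi,0)\in L^2$. By (M2), $\xi=\xi_p$ for some $p\ne0$. Lemma 6 gives $\mathcal H(\xi)>0$, a contradiction. ∎

## 6. Behaviour at infinity

We return to a monopole on $X$ satisfying (1.1). In this section norms are those of $g$, and constants may depend on the monopole. Let $\Sigma_R=\{\rho=R\}$ and $\Delta=-\nabla^*\nabla$. The Bianchi identity gives $\Delta\Phi=0$, so $|\Phi|\le m$. On the end, put
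$$n=\Phi/|\Phi|,\qquad \kappa=\langle n,F\rangle-\tfrac12\langle n,[\nabla n\wedge\nabla n]\rangle .$$
This is the curvature of the induced circle connection. It is closed, and its integral over a large fibre sphere is $4\pi k$. For (2.3) it equals $\kappa_0=s^{-2}\sigma_r-\Omega_r$.

The next lemma is essentially in [FNO]. We include a proof because we do not assume finite energy.

**Lemma 8.** *The quantities $[\Phi,F]$ and $\nabla n$ decay exponentially. Moreover $m-|\Phi|=O(\rho^{-5})$ and $\nabla\Phi=O(\rho^{-6})$.*

*Proof.* The connection $A+\Phi\,dt$ on $X\times\mathbb R$ is Yang–Mills. Its curvature $\mathbb F$ tends to zero, because $|\nabla\Phi|\le C|F|$. By $\varepsilon$-regularity, $\nabla\mathbb F\to0$. The Bochner formula has the form
$$\Delta\mathbb F=-[\Phi,[\Phi,\mathbb F]]+\mathrm{Rm}*\mathbb F+[\mathbb F*\mathbb F].$$
Put $\Theta=[\Phi,\mathbb F]$. Then
$$\Delta\Theta=[\Phi,\Delta\mathbb F]+2\sum[\nabla_i\Phi,\nabla_i\mathbb F],\qquad [\Phi,\nabla\mathbb F]=\nabla\Theta-[\nabla\Phi,\mathbb F].$$
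Using $|[\xi,\eta]|\le|\xi^\perp||\eta|+|\xi||\eta^\perp|$, we get
$$\langle\Delta\Theta,\Theta\rangle\ge|\Phi|^2|\Theta|^2-o(1)\,|\Theta|(|\Theta|+|\nabla\Theta|).$$
Thus $\Delta|\Theta|^2\ge m^2|\Theta|^2$ far out. Comparison with $e^{-m\rho/2}$ proves the exponential decay.

It follows that $\Delta|\Phi|=|\Phi||\nabla n|^2$ decays exponentially. The barrier $\rho^{-5}-\rho^{-11/2}$ gives $m-|\Phi|=O(\rho^{-5})$. Interior estimates on balls of radius comparable to $\rho$ give $d|\Phi|=O(\rho^{-6})$. ∎

Consequently, for some $\epsilon>0$,
$$F=\kappa\,n+O(e^{-\epsilon\rho}),\qquad \kappa\wedge\psi=*d|\Phi|+O(e^{-\epsilon\rho}).\tag{6.1}$$
Since $[\psi]=4[\nu]$, Stokes' theorem gives $\|\nabla\Phi\|_{L^2}^2=m\int_{\Sigma_R}\kappa\wedge\psi=16\pi km\operatorname{Vol}(M)$. From now on $k\ge1$.

**Lemma 9.** *The form $\delta=\kappa-k\kappa_0$ is exact on the end. There are $R_j\to\infty$ with $\int_{\Sigma_{R_j}}|\delta|^2=O(R_j^{-5})$.*

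*Proof.* By Leray–Hirsch, $[\delta]$ is the pullback of a class $\varpi\in H^2(M;\mathbb R)$. The classes $[\kappa]^2$ and $[\kappa_0]^2$ are multiples of Pontryagin classes of bundles on $X\simeq M$. So their fibre integrals vanish. Expanding $[\kappa]^2=(k[\kappa_0]+\varpi)^2$ gives $8\pi k\varpi=0$. Hence $\delta$ is exact.

By (6.1), the $\Lambda^2_7$ component of $\delta$ is $O(\rho^{-6})$. With our orientation this gives
$$\delta\wedge\varphi=*\delta+O(\rho^{-6}).\tag{6.2}$$
By (2.1), $\varphi=d\tau_0$, where
$$\tau_0=\Big(\int_0^st^2c^{-3/2}dt\Big)\frac{\sigma_r}{s^2}+\Big(\int_0^s2c^{1/2}dt\Big)\Omega_r=\frac\rho3\,\iota_{\partial_\rho}\varphi+O(1).$$
Let $I(R)=\int_{\Sigma_R}\delta\wedge\delta\wedge\tau_0$. Write $\|\cdot\|$ for the $L^2(\Sigma_R)$ norm, and $\delta_T,\delta_N$ for the tangential and normal parts of $\delta$. Put $\mathcal E=\|\delta\|^2+R^{-4}$.

Stokes' theorem and (6.2) give $I'=\|\delta\|^2+O(R^{-6})$. Contracting $\delta\wedge\delta\wedge\varphi$ with $\partial_\rho$ and using (6.2) gives
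$$3I=R(\|\delta_T\|^2-\|\delta_N\|^2)+O(\mathcal E).\tag{6.3}$$

Write $\delta_T=d\vartheta$ with $\vartheta$ coclosed on $\Sigma_R$. The link of the Ricci-flat asymptotic cone has Einstein constant $5$, so $\mathrm{Ric}_{\Sigma_R}\ge(5-C/R)R^{-2}$. Bochner's formula and $|\nabla\vartheta|^2\ge\frac12|d\vartheta|^2$ give
$$\|d\vartheta\|^2\ge(10-C/R)R^{-2}\|\vartheta\|^2.$$
Since $I=\int_{\Sigma_R}\vartheta\wedge\delta\wedge\varphi$, (6.2) now yields
$$\sqrt{40}\,|I|\le2R\|\delta_T\|\|\delta_N\|+O(\mathcal E).\tag{6.4}$$

Combine (6.3) and (6.4), using $9+40=49$. The result is $7|I|\le R\|\delta\|^2+O(\mathcal E)$. With $t=R+C$ for a suitable $C$, this becomes
$$tI'\ge7|I|-Ct^{-4}.$$
Hence $(t^{-7}I)'\ge-Ct^{-12}$. Since $\delta\to0$, we have $t^{-7}I\to0$, and integration to infinity gives $I\le Ct^{-4}$. Similarly $(t^7I)'\ge-Ct^2$ gives $I\ge-Ct^{-4}$. Therefore $\int_R^{2R}\|\delta\|^2=O(R^{-4})$, which proves the lemma. ∎

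## 7. Proofs of the main theorems

Let the monopole have charge $k\ge1$ and mass $m\ge4k$. Apply Sections 3 and 4 with the invariant solution of mass $\lambda=m/k$. For $o\in M$, let $v_o$ be the restriction of the monopole to the fibre over $o$, rescaled by $\lambda$. Its Higgs field has norm at most $k$.

**Proposition 10.** *We have*
$$\lambda\int_X\mathcal D\,d\mu+\int_MJ_\lambda(v_o)\,\nu=k^2\operatorname{Vol}(M)\,J_\lambda(u_\lambda).\tag{7.1}$$

*Proof.* By Proposition 2 and (4.3), for large $R$,
$$\int_{\rho\le R}(\mathcal D+q)\,d\mu=\int_{\Sigma_R}\Big(\tfrac14\langle F\wedge F\rangle\wedge\tau_1+\langle\Phi,F\rangle\wedge\psi_1-U_r\,\sigma_r\wedge\nu\Big).$$
The boundary integrand is a quadratic form in $(\Phi,F|_{\Sigma_R})$ with $K$-invariant coefficients. These coefficients are $O(R^2)$ in the metric $g$. Indeed $s\sim R^2/4$, and
$$|\tau_1|=O(R^2),\quad|\psi_1|=O(R),\quad Y=O(R^4),\quad Z=O(R^5),\quad|\sigma_r\wedge\nu|=O(R^{-2}).$$

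Put $f=|\Phi|-kh$, which is $O(\rho^{-5})$. Up to exponentially small errors,
$$(\Phi,F)=\big(k(h,\kappa_0)+(f,\delta)\big)\,n.$$
Expand the boundary integral accordingly.

*The term independent of $(f,\delta)$* is $k^2$ times the boundary integral of the invariant solution, up to $o(1)$. That solution has $\mathcal D=0$. So this term tends to $k^2\lambda^{-1}\operatorname{Vol}(M)J_\lambda(u_\lambda)$.

*The term linear in $\delta$* is $\int_{\Sigma_R}\delta\wedge\Upsilon$ for an invariant 4-form $\Upsilon$. The isotropy representation of $\Sigma_R$, which is $Sp(2)/Sp(1)U(1)$ or $SU(3)/T^2$, has no trivial summand. So there are no nonzero invariant 5-forms, and $d\Upsilon=0$. The term vanishes because $\delta$ is exact.

*The term linear in $f$* is a polynomially bounded multiple of the mean $\bar f(R)$ over $\Sigma_R$. Apply (6.1) to both monopoles and use $\int_{\Sigma_R}\delta\wedge\psi=0$. This shows that $\bar f'$ decays exponentially. Since $\bar f\to0$, so does $\bar f$.

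*The remaining terms* are bounded by $CR^2\int_{\Sigma_R}(|\delta|^2+f^2)$. This tends to zero along the sequence in Lemma 9.

Finally, $\mathcal D\ge0$, and by Lemma 4(1) $q$ is bounded below by an integrable function. Monotone convergence and Fubini's theorem give (7.1). ∎

**Proof of Theorem B.** By (7.1), Lemma 4 and the bound $k$ on the rescaled Higgs fields,
$$\int_X\mathcal D\,d\mu+\frac1\lambda\int_M\int_{\mathbb R^3}|z(v_o)|_\lambda^2\,dx\,\nu\le\frac{Ck^2}\lambda=\frac{Ck^3}m .$$
In the metric $g$, the first integrand satisfies
$$\mathcal D\,d\mu\ge\tfrac1{10}\big(|F^{\rm mix}|^2+|F^+|^2+|\nabla^h\Phi|^2\big)\,\mathrm{vol}_g.$$
Since $\tilde E^\perp=E^\perp$, the second term is at least $\int_Xs^2|E^\perp|^2d\mu$ in unscaled variables. The energy density of the vertical part of $(\nabla\Phi)^\perp$ is $4c^{3/2}|E^\perp|^2d\mu$. The theorem follows from $s^2c^{-3/2}\ge C^{-1}\min(\rho,1)^2$. ∎

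**Proof of Theorem A.** Now $k=1$ and $\lambda=m\ge m_0$. A fibre sphere in $\Sigma_R$ has area $O(R^2)$. So Lemma 8 and (6.1) show that every $v_o$ is admissible. Theorem 5 gives $J_m(v_o)\ge J_m(u_m)$. By (7.1), $\mathcal D\equiv0$, and $v_o$ is gauge equivalent to $u_m$ for almost every $o$.

It remains to assemble these fibrewise equivalences. Regard $\Lambda$ as a smooth bundle map from the pullback of $\Lambda^2_-M$ to the adjoint bundle. Let $\Lambda^0$ be the corresponding map for Oliveira's monopole $(A^0,\Phi^0)$. It is invertible by (2.4).

By (2.2), every fibrewise equivalence carries $\Lambda^0$ to $\Lambda$. It therefore agrees with the smooth, globally defined map $\Lambda(\Lambda^0)^{-1}$. By continuity, this map is an isomorphism of $SO(3)$-bundles over all of $X$, and it identifies the Higgs fields and the vertical covariant derivatives.

After this identification, $A=A^0+\sum\vartheta_j\,dt^j$, where the $t^j$ are local coordinates on $M$. Both connections have zero mixed curvature, because $\mathcal D=0$. Hence each $\vartheta_j$ is $A^0$-parallel along the fibres. By (2.4), the fibre curvature of $A^0$ spans the Lie algebra, so $\vartheta_j=0$. Thus $(A,\Phi)=(A^0,\Phi^0)$. ∎
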